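# Larsen's conjecture on word maps is false, but holds almost everywhere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Larsen asked in 2008 whether every non-trivial word map is surjective on $\mathrm{SU}(n)$ for all large $n$. The answer is no: $[x,yx^2y^{-1}]$ is not surjective on $\mathrm{SU}(n)$ for any even $n$. We also prove two positive results for every non-trivial word. It is surjective on $\mathrm{Sp}(n)$, $\mathrm{SO}(2n)$ and $\mathrm{SO}(2n+1)$ whenever $n$ is divisible by a suitable power of two. In every compact classical group, its image contains all elements with sufficiently dense spectrum, and so has Haar measure at least $1-e^{-cn^2}$ for large $n$.

## 1. Introduction

Let $F$ be the free group on $x_1,\dots,x_d$. A word $w\in F$ defines a map $G^d\to G$ on every group $G$. Its image $w(G)$ is invariant under conjugation. We write $[a,b]=aba^{-1}b^{-1}$ and $R'=[R,R]$, and $\mathrm{Sp}(n)\subset \mathrm U(2n)$ is the compact symplectic group. A Lie group is called simple if its Lie algebra is simple.

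In 2008 Larsen asked whether every $w\ne1$ is surjective on $\mathrm{SU}(n)$ for all sufficiently large $n$ [ET, §1]. The corresponding assertion for connected compact simple Lie groups of large rank is known as Larsen's conjecture [ST, §1], [GKP, §2.1].

### Previous results

- Gotô [Go] proved that the commutator is surjective on every connected compact semisimple group.
- Lindenstrauss and Thom showed that for fixed $n$ there are non-trivial words with arbitrarily small image in $\mathrm{SU}(n)$ (see [Th]). These words depend on $n$, so they do not contradict the conjecture.
- Elkasapy and Thom [ET] proved that a two-variable word $w\notin F''$ is surjective on $\mathrm{SU}(n)$ if the least prime factor of $n$ is large. They asked whether this restriction is necessary.
- Hui, Larsen and Shalev [HLS] proved that $w(G)\tilde w(G)=G$ for any $w,\tilde w\neq1$ and all compact classical $G$ of large rank.
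- Schneider and Thom [ST] proved that, for any $w\neq1$, every element of $\mathrm U(n)$ differs from a value of $w$ by a matrix of rank $o(n)$.

For recent results on particular words in $\mathrm{SU}(2)$, see [Ra].

### New results

**Theorem A.** *Let $w_k=[x,\,yx^ky^{-1}]$, where $k\ge1$.*

1. *The word $w_k$ is surjective on $\mathrm{SU}(n)$ if and only if $\gcd(k,n)=1$. Otherwise it misses $e^{2\pi i/n}I$.*
2. *The word $w_2$ is surjective on $\mathrm{Sp}(n)$, or on $\mathrm{SO}(2n)$ with $n\geq3$, if and only if $n$ is even. Otherwise it misses $-I$.*

This answers Larsen's question negatively and disproves the conjecture in types $A$, $C$ and $D$. It also shows that the restriction in the Elkasapy–Thom theorem cannot be dropped: $w_{m!}$ is surjective on $\mathrm{SU}(n)$ exactly when all prime factors of $n$ exceed $m$. To my recollection, the failure of essentially the word $w_2$ on the single group $\mathrm{SU}(2)$ goes back to Mycielski [My].

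**Theorem B.** *For every $w\ne1$ there is a power of two $q$ such that $w$ is surjective on every connected compact simple Lie group of type $B_n$, $C_n$ or $D_n$ with $q\mid n$.*

Thus the weak form of the conjecture, surjectivity in infinitely many ranks, holds for all words in these types.

A unitary matrix has *$\delta$-dense spectrum* if every open arc of length $\delta$ on the unit circle contains one of its eigenvalues. For an element of $\mathrm{Spin}(n)$ we use its image in $\mathrm{SO}(n)$.

**Theorem C.** *For every $w\neq1$ there are $\delta,c>0$ with the following property. If $G$ is $\mathrm{SU}(n)$, $\mathrm{Sp}(n)$, $\mathrm{SO}(n)$ or $\mathrm{Spin}(n)$, then $w(G)$ contains every element with $\delta$-dense spectrum. For all large $n$, the Haar probability measure of $G\setminus w(G)$ is at most $e^{-cn^2}$.*

Two sets of measure greater than $1/2$ have product $G$, so Theorem C implies the theorem of [HLS] quoted above.

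Klyachko and Thom [KT] state a variant of the conjecture for $\mathrm{PU}(n)$. The elements shown to be missed in Theorem A are central, so we do not decide that variant. Theorem C proves it outside a set of measure $e^{-cn^2}$.

### Method

The proof in [HLS] rests on Gotô's observation that every element of a maximal torus is a commutator with a lift of a Coxeter element. Our counterexample has a parallel with this observation, and our positive results extend it.

For a generator of the centre of $\mathrm{SU}(n)$, Gotô's construction is forced: both entries of the commutator must be conjugate to Coxeter lifts. The word $w_k$ can prevent this.

For the positive results we replace the Coxeter element by a subgroup of the Weyl group built from $w$. In types $B$, $C$ and $D$ this reaches the whole torus when $q\mid n$. In type $A$ it reaches a subtorus of bounded codimension, and we remove the remaining constraints using eigenvalue repulsion.

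### Results used

**(R1)** (Magnus; see [Fo].) If $R\trianglelefteq F$, then all Fox derivatives of $w$ vanish in $\mathbb Z[F/R]$ if and only if $w\in R'$.

**(R2)** (Brown; Farkas–Snider [FS].) The integral group ring of a finitely generated, torsion-free, virtually abelian group has no zero divisors.

**(R3)** (Borel [Bo].) A non-trivial word map on a connected semisimple algebraic group is dominant. Consequently, on a connected compact semisimple group $G$ it is a submersion on a dense open subset of $G^d$.

## 2. Gotô's argument for a general word

Fix a variable, say $x_1$. Suppose $x_1^{\pm1}$ occurs $\ell$ times in the reduced word $w$, with exponents $\varepsilon_1,\dots,\varepsilon_\ell\in\{\pm1\}$. Let $p_j$ be the prefix of $w$ that ends just before the $j$-th occurrence if $\varepsilon_j=1$, and just after it if $\varepsilon_j=-1$.

For a tuple $u=(u_1,\dots,u_d)$ and an element $h$ of any group,

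$$
w(hu_1,u_2,\dots,u_d)=\Big(\prod_{j=1}^{\ell}p_j(u)\,h^{\varepsilon_j}\,p_j(u)^{-1}\Big)\,w(u).\tag{1}
$$

The element $D=\sum_j\varepsilon_jp_j\in\mathbb Z[F]$ is the Fox derivative of $w$ with respect to $x_1$. Versions of the next lemma appear in [ET] and [ST].

**Lemma 1.** *Let $G$ be a connected compact Lie group with maximal torus $T$, and let its Weyl group $W$ act on $\mathfrak t=\operatorname{Lie}T$. Suppose a homomorphism $\rho:F\to W$ satisfies $\rho(w)=1$, and $\rho(D)$ is invertible on $\mathfrak t$ for some Fox derivative $D$ of $w$. Then $w(G)=G$.*

*Proof.* Say $D$ is the derivative with respect to $x_1$. Lift each $\rho(x_j)$ to $u_j\in N_G(T)$. Then $w(u)\in T$. For $X\in\mathfrak t$, equation (1) gives

$$w(\exp(X)u_1,u_2,\dots,u_d)=\exp(\rho(D)X)\,w(u).$$

These values cover $T$, which meets every conjugacy class. ∎

Taking $\rho$ trivial shows that every $w\notin F'$ is surjective on $G$. In proving Theorems B and C we therefore assume $1\ne w\in F'$.

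## 3. Proof of Theorem A

**Non-surjectivity.** Suppose $w_k(x,y)=\zeta I$ with $x,y\in\mathrm U(N)$. Put $v=yx^ky^{-1}$. Then

$$xvx^{-1}=\zeta v,\qquad vxv^{-1}=\zeta^{-1}x.$$

So the eigenvalue multisets of both $x$ and $v$ are invariant under multiplication by $\zeta$.

First let $N=n$ and $\zeta=e^{2\pi i/n}$. Each spectrum is then a full coset of the group of $n$-th roots of unity. In particular, $v$ has $n$ distinct eigenvalues. If $a=\gcd(k,n)>1$, then $x$ has distinct eigenvalues $\lambda$ and $\zeta^{n/a}\lambda$ with the same $k$-th power. Since $v$ is conjugate to $x^k$, it has a repeated eigenvalue. This is a contradiction.

Next let $k=2$ and $\zeta=-1$. The eigenvalues of $x$ come in pairs $\pm\lambda$, so every eigenvalue of $v$ has even multiplicity. The eigenvalues of $v$ also come in opposite pairs with equal multiplicities. Hence $4\mid N$. Thus $w_2$ misses $-I$ in $\mathrm{Sp}(n)$ and $\mathrm{SO}(2n)$ when $n$ is odd.

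**Surjectivity.** For $c\in W$, set $\rho(x)=c$ and $\rho(y)=1$. Then $\rho(w_k)=1$, and the Fox derivative of $w_k=xyx^ky^{-1}x^{-1}yx^{-k}y^{-1}$ with respect to $y$ maps to

$$c-c^{k+1}+c^k-1=(c-1)(1-c^k).$$

By Lemma 1, it suffices that no eigenvalue of $c$ on $\mathfrak t$ be a $k$-th root of unity.

For $\mathrm{SU}(n)$ with $\gcd(k,n)=1$, take an $n$-cycle. Its eigenvalues on $\mathfrak t$ are the non-trivial $n$-th roots of unity.

The group $W(B_n)=W(C_n)$ consists of the signed permutation matrices, and $W(D_n)$ consists of those with an even number of minus signs. A *negative $r$-cycle* is an $r$-cycle matrix with one sign changed. Its characteristic polynomial is $z^r+1$, which does not vanish at $\pm1$ when $r$ is even. For $k=2$ and even $n$, take a negative $n$-cycle in type $C_n$. In type $D_n$, take the direct sum of negative cycles of lengths $2$ and $n-2$. ∎

## 4. Proof of Theorem B

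The following lemma supplies the replacement for the Coxeter element.

**Lemma 2.** *Let $1\neq w\in F'$ and let $p$ be a prime. There are a power $m$ of $p$ and a homomorphism $\sigma:F\to\mathrm{GL}_m(\mathbb Z[z^{\pm1}])$ such that:*

1. *every matrix in $\sigma(F)$ is monomial, and its non-zero entries are powers of $z$;*
2. *$\sigma(w)=1$;*
3. *$\Delta(z):=\det\sigma(D)\ne0$ for some Fox derivative $D$ of $w$.*

*Proof.* Put $R_0=F$ and $R_{j+1}=R_j^pR_j'$. These are normal subgroups of $p$-power index. Their intersection is trivial because $F$ is residually a finite $p$-group.

Since $1\neq w\in R_0'$, there is a largest $j$ with $w\in R_j'$. Put $R=R_j$. As $R''\subset R_{j+1}'$, we have

$$w\in R'\setminus R''.$$

Let $Q=F/R'$ and $A=R/R'$. Then $A$ is a finitely generated free abelian normal subgroup of $Q$, of index $m=[F:R]$. The word $w$ is trivial in $Q$. By (R1) applied to $R'$, some Fox derivative $D$ of $w$ is non-zero in $\mathbb Z[Q]$.

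The group $Q$ is torsion-free, as observed by Higman. Indeed, suppose $f\in F$ has finite order modulo $R'$, and let $E=\langle f,R\rangle$. The group $E/E'$ is free abelian and $R'\subset E'$, so $f\in E'$. Since $E/R$ is cyclic, $E'\subset R$. Thus $f\in R$, and $f\in R'$ because $A$ is torsion-free.

By (R2), left multiplication by $D$ is injective on $\mathbb Z[Q]$. This is a free right $\mathbb Z[A]$-module of rank $m$, with a basis of coset representatives. In this basis $F$ acts by monomial matrices with non-zero entries in $A$, and the matrix of $D$ has non-zero determinant in the domain $\mathbb Z[A]$.

Choose a homomorphism $A\to\langle z\rangle$ that is injective on the finite support of this determinant. Applying it to the matrix entries gives $\sigma$. ∎

If $C$ is an $r\times r$ signed permutation matrix, substituting $C$ for $z$ gives a representation $\sigma_C$ of $F$ by signed permutation matrices of size $mr$. Over $\mathbb C$, it is the direct sum of the specializations $z=\zeta$, where $\zeta$ runs through the eigenvalues of $C$. On such a summand, $D$ has determinant $\Delta(\zeta)$.

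*Proof of Theorem B.* Apply Lemma 2 with $p=2$. Choose a power of two $r_0\geq2$ such that no zero of $\Delta$ is a root of unity of order divisible by $2r_0$. Set $q=2mr_0$.

If $q\mid n$, write $n=2mr$ with $r_0\mid r$. Let $C$ be the direct sum of two negative $r$-cycles. Every power of $C$ has an even number of minus signs, so

$$\sigma_C(F)\subset W(D_n)\subset W(B_n)=W(C_n).$$

Every eigenvalue $\zeta$ of $C$ satisfies $\zeta^r=-1$, and therefore has order divisible by $2r_0$. Hence $\sigma_C(D)$ is invertible, and Lemma 1 applies. ∎

## 5. Three lemmas for the unitary case

Since $w\in F'$, multiplying its arguments by scalars does not change its value. Thus $w(\mathrm U(n))=w(\mathrm{SU}(n))$.

The first lemma puts a subtorus of bounded codimension in this image.

**Lemma 3.** *There is $M=M(w)$ such that, for every $L$ and all $n\ge n_0(w,L)$, there exist:*

- *an action of $F$ on a set $\Omega$ of size $n$;*
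- *a partition $\Omega=\Omega_1\sqcup\dots\sqcup\Omega_\mu$ with $\mu\le M$ and all $|\Omega_\nu|\ge L$;*
- *a continuous map $\theta\mapsto u(\theta)\in\mathrm U(n)^d$, defined on the space $\Theta$ of vectors in $\mathbb R^\Omega$ that sum to zero on each $\Omega_\nu$.*

*Here each $u_j(\theta)$ is monomial with the underlying permutation of $x_j$, and $w(u(\theta))=\operatorname{diag}(e^{i\theta})$.*

*Proof.* Take $m,\sigma,D,\Delta$ from Lemma 2. Let $a\geq1$ be a common multiple of the orders of the roots of unity at which $\Delta$ vanishes.

Given $r\geq1$, let $C$ be the permutation matrix of translation by $1$ on $\mathbb Z/r$. Then $\sigma_C$ is a permutation representation on $\{1,\dots,m\}\times\mathbb Z/r$. Put $a'=\gcd(a,r)$, and partition this set into the fibres of its projection to $\{1,\dots,m\}\times\mathbb Z/a'$. There are at most $ma$ parts, each of size at least $r/a$.

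The functions constant on the parts form the sum of the $\zeta$-summands with $\zeta^{a'}=1$. So $\Theta\otimes\mathbb C$ is the sum of the other summands. On those $\Delta(\zeta)\ne0$, because $\zeta^r=\zeta^a=1$ implies $\zeta^{a'}=1$. Hence $\sigma_C(D)$ restricts to an automorphism of $\Theta$.

For $\theta\in\Theta$, let $X\in\Theta$ solve $\sigma_C(D)X=\theta$. Start with the tuple $(\sigma_C(x_j))_j$, and multiply the entry for the variable of $D$ on the left by $\operatorname{diag}(e^{iX})$. By (1), the resulting tuple $u(\theta)$ has the required value.

This handles $n=mr$ for all large $r$. Carry out the construction for $p=2$ and $p=3$, obtaining coprime values $m_2$ and $m_3$. Every sufficiently large $n$ equals $m_2r_2+m_3r_3$ with both $r_2$ and $r_3$ above any prescribed bound. Take the direct sum of the two constructions. ∎

In particular, the rank bound $o(n)$ of [ST] for unitary groups can be replaced by a constant depending only on $w$.

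The second lemma provides a fixed auxiliary block. We take $x_1$ to be a variable that occurs in $w$, with prefixes $p_1,\dots,p_\ell$ as in Section 2.

**Lemma 4.** *Suppose $w$ is cyclically reduced and not a proper power. Given $M$, there are $k\ge M$, a tuple $b\in\mathrm{SU}(k)^d$, an orthonormal eigenbasis $e_1,\dots,e_k$ of $w(b)$, and vectors $v_1,\dots,v_M\in\mathbb C^k$ such that:*

1. *$w(b)$ has distinct eigenvalues, and $w:\mathrm{SU}(k)^d\to\mathrm{SU}(k)$ is a submersion at $b$;*
2. *for $\nu\le M$, the inner product $\langle p_j(b)v_\nu,e_\nu\rangle$ equals $1$ if $j=1$ and $0$ otherwise.*

*Proof.* The $p_j$ are distinct because $w$ is reduced. We claim that $h=p_jp_{j'}^{-1}\notin\langle w\rangle$ for $j\ne j'$. Otherwise, after exchanging the indices if necessary, $p_j=w^ap_{j'}$ with $a\ge1$. The right side is reduced as written, so $p_j=w$ and $p_{j'}=1$. Then $w$ begins with $x_1$ and ends with $x_1^{-1}$, a contradiction.

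The centralizer of a non-trivial power of $w$ is $\langle w\rangle$. Put $K=4\ell^2$. For each $h$ as above, the elements $w^ahw^{-a}$ with $0\le a<K$ are therefore distinct. Choose a finite quotient of $F$, of order $k\ge2M$, in which each of these lists remains distinct.

Let $b^0$ be the tuple of generators in the regular representation of this quotient, rescaled to have determinant one. Set

$$A_h=\frac1K\sum_{a=0}^{K-1}w^ahw^{-a}\in\mathbb C[F].$$

At $b^0$ the summands are orthogonal in the Hilbert–Schmidt inner product, so $\|A_h(b^0)\|_{\rm HS}^2=k/K$.

By (R3), condition 1 holds on a dense set of tuples. Choose such a $b$ with $\|A_h(b)\|_{\rm HS}^2<2k/K$ for every $h$, and choose an orthonormal eigenbasis $(e_l)$ of $w(b)$. Since $\langle A_h(b)e_l,e_l\rangle=\langle h(b)e_l,e_l\rangle$, we get

$$\sum_{l=1}^k\ \sum_{j\ne j'}\big|\langle p_{j'}(b)^{-1}e_l,\ p_j(b)^{-1}e_l\rangle\big|^2<\frac{2k\ell^2}{K}=\frac k2.$$

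So the inner sum is less than $1$ for at least $M$ indices $l$. Number these $1,\dots,M$. For each such $l$, the Gram matrix of the unit vectors $p_j(b)^{-1}e_l$ is invertible. These vectors are thus linearly independent, and $v_l$ exists by duality. ∎

The third lemma is standard first-order perturbation theory.

**Lemma 5.** *Fix a unitary matrix $U_0$. Let $U=(I+iH)U_0+O(\gamma^2)$ be unitary, where $H=O(\gamma)$ is Hermitian and $\gamma$ is small. If $e^{i\beta}$ is an eigenvalue of $U_0$, then the eigenangles of $U$ near $\beta$ are $\beta+\eta+O(\gamma^2)$, where $\eta$ runs with multiplicity through the eigenvalues of the compression of $H$ to the $e^{i\beta}$-eigenspace.*

*Proof.* Write $H=H_0+H_1$, where $H_0$ is the block-diagonal part for the eigenspaces of $U_0$. The operator $1-\operatorname{Ad}U_0$ is invertible on Hermitian matrices with zero diagonal blocks. So $X-U_0XU_0^{-1}=-H_1$ for some Hermitian $X=O(\gamma)$. Then

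$$e^{iX}Ue^{-iX}=e^{iH_0}U_0+O(\gamma^2).$$

By the Hoffman–Wielandt inequality, the eigenvalues of two unitary matrices can be matched to within their Hilbert–Schmidt distance. ∎

## 6. Proof of Theorem C

### 6.1. Unitary groups, when $w$ is not a proper power

We may assume that $w$ is cyclically reduced. Fix $M$ from Lemma 3 and $k,b,e_l,v_\nu$ from Lemma 4. Write $w(b)e_l=e^{i\beta_l}e_l$ with $\sum_l\beta_l=0$.

Since $w$ is a submersion at $b$, there is a smooth family $b(\psi)$, defined for small $\psi\in\mathbb R^k$ of sum zero, such that

$$b(0)=b,\qquad w(b(\psi))e_l=e^{i(\beta_l+\psi_l)}e_l.$$

Also fix $M\ell$ *spare angles*, distinct modulo $2\pi$ from each other and from the $\beta_l$.

All implied constants below depend only on these data, and not on the dimension. The parameter $\gamma>0$ is small in terms of these data, and $\delta$ is small in terms of $\gamma$. Put

$$P=\lceil2\pi/\gamma^2\rceil,\qquad L=MP+M\ell^2+1.$$

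Let $g\in\mathrm{SU}(N)$ have $\delta$-dense spectrum. Then $N\geq 2\pi/\delta$, so for small $\delta$ Lemma 3 applies with this $L$ and $n=N-k$. Regard

$$\mathcal B=\Omega\sqcup\{e_1,\dots,e_k\}$$

as an orthonormal basis of $\mathbb C^N$.

Choose $f_\nu\in\Omega_\nu$ for $\nu=1,\dots,\mu$, and put $a_\nu=p_1^{-1}f_\nu$, in such a way that the sets

$$S_\nu=\{p_ja_\nu:1\le j\le\ell\}$$

are pairwise disjoint. This can be done greedily, since each earlier choice excludes at most $\ell^2$ points. Let

$$J=S_1\cup\dots\cup S_\mu\cup\{e_1,\dots,e_k\},\qquad |J|\le M\ell+k.$$

Define $\alpha\in\mathbb R^J$ by $\alpha(e_l)=\beta_l$ and $\alpha(f_\nu)=\beta_\nu$, and give the other points of $J$ distinct spare angles. The matrix $U_0=\operatorname{diag}(e^{i\alpha})$ has a double eigenvalue on each pair $\{f_\nu,e_\nu\}$, and its other eigenvalues are simple. Up to relabelling there are only finitely many possibilities for $U_0$, so the constants in Lemma 5 are uniform.

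Let $\alpha^\gamma$ be obtained from $\alpha$ by adding $\gamma$ at $f_\nu$ and subtracting $\gamma$ at $e_\nu$, for each $\nu\le\mu$.

**Step 1: arranging the eigenvalues.** We claim that $g$ is conjugate to $\operatorname{diag}(e^{it})$ for some $t\in\mathbb R^{\mathcal B}$ with

$$
t|_J=\alpha^\gamma+O(\gamma^2),\qquad
\sum_{\Omega_\nu}t=\gamma+O(\gamma^2)\quad(\nu\le\mu),\qquad
\sum_{\mathcal B}t=0.\tag{2}
$$

Cut the circle into $P$ equal arcs. For small $\delta$, each contains at least $M\ell+k+M$ eigenvalues of $g$. First assign to the points of $J$ eigenvalues whose angles are within $\gamma^2$ of $\alpha^\gamma$. From the remaining eigenvalues set aside $\mu-1$ disjoint reserves, each containing one eigenvalue from every arc.

For each $\nu<\mu$, fill all but one of the vacant positions of $\Omega_\nu$ with unreserved eigenvalues. There are enough of these because $\Omega_\mu$ has more than $MP$ vacant positions. Fill the last position from the $\nu$-th reserve so that the angle sum over $\Omega_\nu$ is within $\gamma^2$ of $\gamma$ modulo $2\pi$.

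Put all unused eigenvalues in $\Omega_\mu$. We have $\det g=1$ and $\sum_lt(e_l)=-\mu\gamma+O(\gamma^2)$. So the sum over $\Omega_\mu$ is also $\gamma+O(\gamma^2)$ modulo $2\pi$.

Changing one entry in each $\Omega_\nu\setminus J$ by a multiple of $2\pi$ gives the middle condition of (2). The total sum is now $O(\gamma^2)$ and lies in $2\pi\mathbb Z$, so it is zero.

**Step 2: a family of word values.** Consider the compact convex set

$$\mathcal Y=\Big\{y\in\mathbb R^J:\ \sum_Jy=\sum_Jt,\quad \|y-t|_J\|_\infty\le\gamma^{3/2}\Big\}.$$

Given $y\in\mathcal Y$, extend it to $\mathcal B$ by setting $y=t$ outside $J$. Put

$$\kappa_\nu=\sum_{\Omega_\nu}y=\gamma+O(\gamma^{3/2}).$$

Obtain $\theta\in\mathbb R^{\mathcal B}$ from $y$ by subtracting $\kappa_\nu$ at $f_\nu$ and adding $\kappa_\nu$ at $e_\nu$, for each $\nu\le\mu$. Then $\theta$ sums to zero on each $\Omega_\nu$, and hence also on $\{e_1,\dots,e_k\}$. Moreover $\theta|_J=\alpha+O(\gamma^{3/2})$.

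With $\psi_l=\theta(e_l)-\beta_l$, the tuple

$$u=u(\theta|_\Omega)\oplus b(\psi)$$

is therefore defined, and $w(u)=\operatorname{diag}(e^{i\theta})$.

The vectors $y$ and $\theta$ have the same midpoint $m_\nu$ on the pair $\{f_\nu,e_\nu\}$. Write

$$y(f_\nu)=m_\nu+\rho_\nu,\quad y(e_\nu)=m_\nu-\rho_\nu,\qquad \theta(f_\nu)=m_\nu+\tau_\nu,\quad\theta(e_\nu)=m_\nu-\tau_\nu.$$

Here $\rho_\nu=\gamma+O(\gamma^{3/2})$ and $\tau_\nu=O(\gamma^{3/2})$. We now couple the two blocks in order to push each pair of eigenangles back apart. Set

$$s_\nu=\sqrt{\rho_\nu^2-\tau_\nu^2},\qquad Y=\sum_{\nu\le\mu}s_\nu\,(a_\nu v_\nu^*+v_\nu a_\nu^*),\qquad Y_j=p_j(u)\,Y\,p_j(u)^{-1}.$$

These matrices are Hermitian, traceless and $O(\gamma)$. By (1),

$$g_y:=w(e^{iY}u_1,u_2,\dots,u_d)=\Big(\prod_{j=1}^\ell e^{i\varepsilon_jY_j}\Big)\operatorname{diag}(e^{i\theta}).$$

The vector $p_j(u)a_\nu$ is a unit multiple of a basis vector in $S_\nu$, and $p_j(u)v_\nu$ lies in $\mathbb C^k$. So every $Y_j$ is supported on $\mathbb C^J$. Consequently

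$$g_y=U_y\oplus\operatorname{diag}(e^{it})|_{\mathcal B\setminus J},\tag{3}$$

where $U_y$ is a unitary matrix on $\mathbb C^J$ that depends continuously on $y$.

**Step 3: the spectrum of $U_y$.** Put $E=\sum_j\varepsilon_jY_j$ and $H=E+\operatorname{diag}(\theta|_J-\alpha)$. Then $H=O(\gamma)$ and

$$U_y=(I+iH)U_0+O(\gamma^2).$$

The diagonal of $E$ is zero. Since the sets $S_\nu$ are disjoint,

$$\langle Ee_\nu,f_\nu\rangle=s_\nu\sum_j\varepsilon_j\,\langle e_\nu,\,p_j(b(\psi))v_\nu\rangle\,\langle p_j(u)a_\nu,\,f_\nu\rangle.$$

By Lemma 4, the first inner product is $1+O(\gamma)$ for $j=1$ and $O(\gamma)$ otherwise. The second has modulus $1$ for $j=1$ and at most $1$ otherwise. Hence

$$|\langle Ee_\nu,f_\nu\rangle|=s_\nu+O(\gamma^2),$$

whatever the phases in the monomial matrices $u(\theta|_\Omega)$ are.

Apply Lemma 5. A simple eigenvalue of $U_0$, at $\omega\in J$, gives the eigenangle $\theta(\omega)+O(\gamma^2)=y(\omega)+O(\gamma^2)$. The double eigenvalue at $\{f_\nu,e_\nu\}$ gives the two eigenangles

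$$m_\nu\pm\sqrt{\tau_\nu^2+s_\nu^2}+O(\gamma^2)=m_\nu\pm\rho_\nu+O(\gamma^2).$$

Let $\Phi(y)\in\mathbb R^J$ list these eigenangles of $U_y$, with the larger of each pair placed at $f_\nu$. Then $\Phi$ is continuous, and

$$\Phi(y)=y+O(\gamma^2)$$

uniformly on $\mathcal Y$. Also $\det U_y=\exp(i\sum_J\theta)=\exp(i\sum_Jy)$. So $\sum_J\Phi(y)-\sum_Jy$ lies in $2\pi\mathbb Z$, and being $O(\gamma^2)$ it vanishes.

**Step 4: an exact solution.** For small $\gamma$, the continuous map

$$y\longmapsto t|_J+y-\Phi(y)$$

sends $\mathcal Y$ into itself. Brouwer's fixed point theorem gives $y$ with $\Phi(y)=t|_J$. By (3), $g_y$ is conjugate to $g$. Thus $g\in w(\mathrm U(N))=w(\mathrm{SU}(N))$.

### 6.2. Unitary groups, for proper powers

Write $w=v^a$, where $v$ is not a proper power. Then $v\in F'$; let $\delta_0$ be the constant obtained for $v$ in §6.1. Choose open arcs $I_1,\dots,I_r$ such that every spectrum meeting all of them is $\delta_0$-dense.

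If the spectrum of $g\in\mathrm{SU}(N)$ is dense enough, then $N>r$ and $g$ has distinct eigenvalues $z_j^a$ with $z_j\in I_j$. Form an $a$-th root $h$ of $g$ using the $z_j$ and arbitrary roots of the other eigenvalues. Since $\det h$ is an $a$-th root of unity, changing one of the other roots makes $\det h=1$. Then $h\in v(\mathrm{SU}(N))$, so $g\in w(\mathrm{SU}(N))$.

### 6.3. Symplectic and orthogonal groups

It suffices to treat a symplectic or spin group $G$. Its rank is large when $\delta$ is small. With $q$ from Theorem B, write the rank as $n_1+n_2$, where $n_1$ is a positive multiple of $q$ and $3\le n_2\le q+2$. There is a natural homomorphism $G_1\times G_2\to G$, where $(G_1,G_2)$ is, according to the type of $G$,

$$(\mathrm{Sp}(n_1),\mathrm{Sp}(n_2)),\quad(\mathrm{Spin}(2n_1),\mathrm{Spin}(2n_2))\quad\text{or}\quad(\mathrm{Spin}(2n_1+1),\mathrm{Spin}(2n_2)).$$

By (R3) and conjugation invariance, $w(G_2)$ contains a non-empty open subset of the standard maximal torus. So there are open arcs $I_1,\dots,I_{n_2}$ with the following property. Whenever $\lambda_j\in I_j$, the standard torus element of $\mathrm{Sp}(n_2)$ or $\mathrm{SO}(2n_2)$ with parameters $\lambda_j$ has a lift $g_2\in w(G_2)$. Only finitely many groups $G_2$, and hence finitely many arcs, are involved.

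For small $\delta$, an element $g\in G$ with $\delta$-dense spectrum has eigenvalues $\lambda_j\in I_j$ with all the $\lambda_j^{\pm1}$ distinct. Splitting off the corresponding quaternionic lines or real planes shows that $g$ is conjugate to the image of some pair $(g_1,g_2)$ with $g_2\in w(G_2)$. In the spin case, we orient the complement compatibly with the chosen planes and absorb the sign of the lift into $g_1$. Theorem B gives $g_1\in w(G_1)$, so $g\in w(G)$.

### 6.4. The measure estimate

It remains to bound the probability that a Haar-random $g$ does not have $\delta$-dense spectrum. We may take $G$ to be $\mathrm{SU}(n)$, $\mathrm{Sp}(n)$ or $\mathrm{SO}(n)$, with natural representation of dimension $N$. By a finite union bound, it suffices to estimate the probability that a fixed arc contains no eigenvalue.

Choose a real trigonometric polynomial $f$ of mean $1$ that is non-positive outside the arc, and let $\Psi(g)=\operatorname{tr}f(g)$. If the arc contains no eigenvalue, then $\Psi(g)\le0$.

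For fixed $j\ne0$, the expectation $\mathbb E\operatorname{tr}g^j$ is bounded as $n\to\infty$ (see [Me]). So $\mathbb E\Psi=N+O(1)$. The function $\Psi$ is $O(\sqrt N)$-Lipschitz for the Hilbert–Schmidt metric.

Concentration of measure on these groups [Me, Ch. 5] states that, for $n\geq3$, a $\Lambda$-Lipschitz function satisfies

$$\mathbb P(\Psi\le\mathbb E\Psi-s)\le\exp(-c_0\,ns^2/\Lambda^2)\qquad(s>0),$$

with an absolute constant $c_0>0$. Taking $s=N/2$ gives the bound $e^{-cn^2}$ for large $n$. This completes the proof of Theorem C. ∎
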